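\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\s}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\DD}{\mathfrak D}
\newcommand{\als}{\boldsymbol\alpha}
\newcommand{\bes}{\boldsymbol\beta}
\newcommand{\HFa}{\widehat{\mathrm{HF}}}
\newcommand{\CFm}{\mathbf{CF}^-}
\newcommand{\CFc}{\mathbf{CF}^-_{\mathrm{comb}}}
\newcommand{\SpinC}{\mathrm{Spin}^c}

\begin{document}

\title[Combinatorial Heegaard Floer homology: the minus version]{Combinatorial Heegaard Floer homology:\\ the minus version from nice diagrams}
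\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the completed Heegaard Floer complex $\CFm$ of a closed oriented 3--manifold, with coefficients in $\Z/2\Z$, by counting bigons and rectangles in a sequence of nice Heegaard diagrams. We prove its invariance by combinatorial and topological arguments alone. This extends the known combinatorial treatment of the $U=0$ theory to the minus, plus and infinity versions.
\end{abstract}

\maketitle

\section{Introduction}

Heegaard Floer theory \cite{OS1,OS2} assigns to a closed, connected, oriented 3--manifold $Y$ and a $\SpinC$ structure $\s$ a free chain complex over a polynomial ring in one variable $U$. We work over $\F=\Z/2\Z$, and write $\CFm(Y,\s)$ for the completion of this complex, which is defined over $\F[[U]]$. The hat, plus and (completed) infinity versions are obtained from it algebraically. Pseudo-holomorphic disks enter both the definition and the proof of invariance.

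Sarkar and Wang \cite{SW} showed that in a \emph{nice} Heegaard diagram the specialization $U=0$ is computed by counting bigons and rectangles. They asked for an extension to the minus and plus versions, and for a proof of invariance that avoids holomorphic disks. For links in $S^3$ both are provided by grid diagrams \cite{MOS,MOST}. For closed 3--manifolds, Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS} gave a topological proof of invariance for a stabilized form of $\HFa$, and later added signs \cite{OSSsigns}. Zhan \cite{Zhan} gave another proof for $\HFa$, using bordered algebras. Beyond $U=0$ there is a combinatorial description of the $U^2=0$ theory \cite{OSSU2}, and Manolescu, Ozsv\'ath and Thurston \cite{MOT} compute all the completed versions from a grid diagram of a surgery link. These two descriptions inherit their invariance from the holomorphic theory. To our knowledge, no combinatorial proof of invariance for closed 3--manifolds has been available once $U\neq0$.

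This paper gives such a proof for the whole complex.

\begin{defn}
A \emph{minimal complex} over $\F[[U]]$ or $\F[U]/U^\ell$ is a finitely generated free complex whose differential is divisible by $U$. A minimal complex attached to $\s$ carries a relative grading by $\Z/\delta(\s)\Z$, in which $U$ has degree $-2$. Here $\delta(\s)$ is the divisibility of $c_1(\s)$ as a function on $H_2(Y;\Z)$.
\end{defn}

\begin{thm}\label{thm:main}
For each $\ell\geq1$, the construction of Sections~\ref{sec:glue} and~\ref{sec:hom} produces, from $\ell$ nice Heegaard diagrams of $Y$, a minimal complex $M_\ell(Y,\s)$ over $\F[U]/U^\ell$. Its isomorphism type depends only on $(Y,\s)$, and $M_{\ell+1}/U^\ell\cong M_\ell$.

Consequently there is a minimal complex $\CFc(Y,\s)$ over $\F[[U]]$, unique up to isomorphism, which reduces to every $M_\ell$. It is an invariant of $(Y,\s)$.
\end{thm}

The construction and the proof use no analysis. The case $\ell=1$ is the invariance of $\HFa(Y,\s)$. Holomorphic curves appear only in the Appendix, where the invariant is identified.

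\begin{thm}\label{thm:ident}
The complex $\CFc(Y,\s)$ is chain homotopy equivalent to $\CFm(Y,\s)$, as a relatively graded complex over $\F[[U]]$.
\end{thm}

On the way we prove that \emph{all} nice diagrams for the same data give the same homotopy type, even when an arbitrary set of further marked points is recorded by variables (Theorem~\ref{thm:nice}). The invariance proof of \cite{OSS} concerns a special class of nice diagrams. An invariance proof for once-pointed nice diagrams was announced by Wang, as reported in \cite{OSS}.

Here is the idea. In a diagram with basepoints $w_1,\dots,w_\ell$ all the variables $U_i$ are expected to act in the same way, so the quotient by the product $U_1\cdots U_\ell$ should see $\CFm/U^\ell$. This quotient involves only domains that miss at least one basepoint. The domains that miss $w_i$ can be counted in a diagram which is nice away from $w_i$. We therefore have $\ell$ computable pieces, which live on different diagrams, and the problem is to glue them.

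To do so we put a marked point, with its own variable, in every region of a nice diagram. The resulting multigraded complex is rigid: it has no automorphism other than the identity. The gluing therefore involves neither choices nor higher homotopies. The marked points are the edges of a graph in $Y$. Any two such graphs lie in a third, and this is what makes the result independent of the diagrams.

Several ingredients come from earlier work. Lemma~\ref{lem:nicify} adapts the algorithm of \cite{SW}; a version without handle slides, for open book diagrams, is in \cite{Pla}. The polygon complex, the strategy of cancelling generators created by a Heegaard move, and the use of twisted coefficients to undo the effect of extra basepoints follow \cite{OSS}. Holomorphic complexes with a variable for each edge or suture were studied in \cite{AE,Bao}. The idea of determining disk counts from their formal properties appears in \cite{MOT}. That objects without negative self-extensions glue is a principle from \cite{BBD}, although we need only an elementary case of it.

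We determine $\CFc$ up to isomorphism and over $\F$. Signs, naturality and cobordism maps are not treated.

Section~\ref{sec:diag} discusses diagrams for graphs. Section~\ref{sec:cpx} defines the complex of a nice diagram and proves its rigidity, and Section~\ref{sec:moves} proves its invariance. The gluing is carried out in Section~\ref{sec:glue}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:hom}. The Appendix contains the proof of Theorem~\ref{thm:ident}.

\section{Heegaard diagrams}\label{sec:diag}

\subsection{Graphs and marked diagrams}

A \emph{graph} in $Y$ will mean a finite, piecewise linearly embedded bipartite graph $\Theta$, with $\ell\ge1$ \emph{sources} and $\ell$ \emph{sinks}, and with a distinguished edge $w_i$ from the $i$th source to the $i$th sink for each $i$. When we write $\Theta\subset\Theta'$, the two graphs have the same vertices and the same distinguished edges.

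A \emph{marked diagram} $\DD=(\Sigma,\als,\bes,P)$ consists of a closed connected oriented surface, two transverse families of $k$ disjoint simple closed curves, and a finite set $P$ of \emph{marks} off the curves. The components of $\Sigma-\als$ and $\Sigma-\bes$ are called \emph{$\alpha$--components} and \emph{$\beta$--components}. Each of them is required to be planar and to contain a mark. The components of $\Sigma-\als-\bes$ are \emph{regions}. The points of $\als\cap\bes$ are \emph{crossings}, and they divide the curves into \emph{segments}. The two sides of a curve are its \emph{banks}. Isotopies and handle slides always avoid the marks.

A marked diagram describes a 3--manifold together with a bipartite graph. The disks bounded by $\als$ cut one handlebody into balls, and we join a source at the center of each ball radially to the marks on its boundary. The sinks are obtained from $\bes$ in the same way. We identify the marks with the edges.

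Puncturing $\Sigma$ at $P$ gives a balanced sutured diagram for the exterior of the graph, with meridians of the edges as sutures. Hence every graph has a diagram, and any two are related by isotopies, handle slides, stabilizations, destabilizations and ambient isotopy (\cite[Propositions 2.14 and 2.15]{Juh}, see also \cite{JTZ}). Deleting or adding marks deletes or adds edges. If $\Theta\subset\Theta'$ and $\Theta\subset\Theta''$, then after a small isotopy fixing $\Theta$ the union $\Theta'\cup\Theta''$ is again a graph.

\begin{defn}
Let $Z\subset P$ be nonempty. A region or a component is \emph{blocked} if it meets $Z$. The set $Z$ is \emph{covering} if all components are blocked. The diagram is \emph{$Z$--nice} if every unblocked region is a bigon or a rectangle. It is \emph{full} if every region contains a mark.
\end{defn}

A $Z$--nice diagram can always be made full by adding marks, and it remains $Z$--nice.

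\subsection{Making a diagram nice}

A diagram without curves is trivially nice, and we ignore this case.

\begin{lem}\label{lem:nicify}
Suppose that every unblocked component of $\DD$ is a disk. Then $\DD$ is isotopic to a $Z$--nice diagram whose regions are disks.

Suppose moreover that $Z$ is covering, that the regions are already disks, and that $b$ is a $\beta$--segment joining two different $\alpha$--curves. Then the isotopy can be chosen to consist of finger moves of $\bes$ which leave $b$ in place and enter blocked regions only with their tips.
\end{lem}

\begin{proof}
Call an unblocked $\alpha$--component a \emph{cap}. Shrink each cap to a thin neighborhood of an arc through its marks. Arrange by an isotopy that these arcs meet $\bes$, and that every curve meets a curve of the other family. The regions in the caps are now bigons and rectangles. From here on we push only fingers of $\bes$. They start outside the caps, and a finger that enters a rectangle of a cap is continued straight across it.

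Every boundary circle of every region contains segments of both kinds. Fingers joining different boundary circles therefore turn all regions into disks. Next, suppose that a bank of a $\beta$--curve lies in a blocked $\beta$--component but meets no blocked region. Push a finger from it, starting away from $b$, along a shortest chain of regions in that component until its tip enters a blocked region. In this way we achieve the following property, which the later moves preserve:
\begin{itemize}
\item[$(*)$] every bank of a $\beta$--curve which lies in a blocked $\beta$--component meets a blocked region.
\end{itemize}

List the regions outside the caps, the blocked ones first, so that each unblocked region shares a $\beta$--segment with an earlier one, its \emph{parent}. These segments can be chosen different from $b$, since $b$ does not separate its $\alpha$--component. Throughout the procedure, every region not on the list will be a bigon or a rectangle. If the last entry is blocked, we are done. If it is an unblocked bigon or rectangle, we strike it off.

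Otherwise the last entry is a $2n$--gon $r$ with $n\ge3$. Call $n-2$ its \emph{badness}. Let $b_*$ be its segment leading to the parent, and let $a_1,\dots,a_n$ be its $\alpha$--segments in cyclic order, with $a_1$ and $a_n$ adjacent to $b_*$. From each $a_j$ follow the \emph{corridor} which leaves $r$ there and goes straight across unlisted rectangles, until it reaches a bigon or a listed region.

We claim that for some $1<j<n$ the corridor does not return to $r$. The corridors lie in a $\beta$--component, which is planar, so the returning ones define a non-crossing pairing of some of the $a_j$. If $a_2,\dots,a_{n-1}$ are all paired, then an innermost pair has the form $a_p,a_{p+1}$. The bank containing the $\beta$--segment between them then runs along this corridor and closes up, without meeting a blocked region. By $(*)$ the $\beta$--component is unblocked, hence a disk. But in a disk no corridor returns, and the claim follows.

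Push a finger from $b_*$ through $r$ and along such a corridor. This cuts $r$ into two pieces of total badness $n-3$, both adjacent to the parent. The parent and the region containing the tip gain two corners each. All other new regions are bigons or rectangles. Replace $r$ on the list by those of the two pieces which have positive badness.

To see that the procedure ends, consider the descendants of one entry of the original list. While they are being treated, the earlier original entries are not cut. A step lowers the total badness of the descendants by one, unless the tip ends in an earlier descendant. In that case the total is unchanged, and the sequence of their badnesses increases lexicographically. This can happen only finitely many times in a row.
\end{proof}

\begin{cor}\label{cor:exists}
For every graph $\Theta$ and every nonempty set $Z$ of edges, $\Theta$ has a $Z$--nice diagram.
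\end{cor}

\begin{proof}
We may assume that $Z=\{z\}$. Let $A_0$ be the $\alpha$--component containing $z$. If some other $\alpha$--component is not a disk, then there is such a component $A$ which is adjacent to $A_0$, say along $\alpha_1$. Choose a disk in $A$ containing all marks of $A$. Sliding $\alpha_1$ over the other boundary circles of $A$ replaces it by the boundary of this disk, and the rest of $A$ is absorbed by $A_0$. Repeat this, do the same for $\bes$, and apply Lemma~\ref{lem:nicify}.
\end{proof}

By an \emph{elementary finger move} we mean the inverse of the removal of an unmarked bigon region. It is performed along an arc, inside one region, from an $\alpha$--segment to a $\beta$--segment.

\begin{lem}\label{lem:minimal}
Suppose that $\DD_0$ has no unmarked bigon region, and that no $\alpha$--curve is isotopic to a $\beta$--curve in $\Sigma-P$. Then every diagram isotopic to $\DD_0$ is obtained from it by elementary finger moves, up to an ambient isotopy fixing $P$.
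\end{lem}

\begin{proof}
This is the uniqueness of minimal position, proved as in \cite[Theorem 2.10]{OSS}. Two unmarked bigon regions cannot share a side, since no curve bounds an unmarked disk. They cannot share both corners, by the hypothesis on the curves. So either they are disjoint, and their removals commute, or they share one corner, and their removals give the same diagram. By induction on the number of crossings, all ways of removing bigons from a given diagram end in the same diagram. That diagram is unchanged by elementary finger moves, hence by isotopies.
\end{proof}

\subsection{Domains and gradings}

Generators $\x$, domains $D\in\pi_2(\x,\y)$ and multiplicities $n_p(D)$ have their usual meaning. We put $n(D)=(n_p(D))_{p\in P}$. Call a quadrant at a crossing \emph{initial} or \emph{terminal} according to whether a convex corner of a domain from $\x$ to $\y$ in that quadrant belongs to $\x$ or to $\y$. Opposite quadrants have the same type. The condition for $D$ to be a domain from $\x$ to $\y$ is that, at each crossing $q$,
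\begin{equation}\label{eq:corner}
\sum(\text{initial multiplicities})-\sum(\text{terminal multiplicities})=[q\in\x]-[q\in\y].
\end{equation}
The index is defined by Lipshitz's formula \cite{Lip},
\[
\mu(D)=e(D)+n_\x(D)+n_\y(D),
\]
where $e$ is the Euler measure and $n_\x,n_\y$ are the point measures. Sarkar \cite{Sar} proved combinatorially that $\mu$ is additive under juxtaposition of domains. A component, regarded as a domain from $\x$ to $\x$, has index $2$.

Let $\DD$ be a diagram for $\Theta$. The basepoints $w_i$ assign to each generator a $\SpinC$ structure on $Y$ \cite{OSlinks}. Two generators are connected by a domain exactly when their structures agree. Periodic domains, by which we mean all 2--chains bounded by whole curves, correspond to the classes $S\in H_2(Y-\{\text{vertices}\})$. At a generator with structure $\s$, such a domain has index
\[
\mu_\s(S)=\langle c_1(\s),S\rangle+2\sum_i S\cdot w_i ,
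\]
by the Chern class formula (compare \cite[Proposition 7.5]{OS2}), which is a topological statement. Define
\[
G(\Theta,\s)=(\Z^P\oplus\Z)\big/\big\{\big((S\cdot p)_{p\in P},\ \mu_\s(S)\big)\big\}.
\]
The generators with structure $\s$ are relatively graded by this group, by $\mathrm{gr}(\x)-\mathrm{gr}(\y)=(n(D),\mu(D))$ for $D\in\pi_2(\x,\y)$.

To each edge $p$ we attach a variable $t_p$ of degree $(p,0)$, and we write $U_i=t_{w_i}$. Let $\n$ be the ideal generated by all the $t_p$, and let $\m=(U_1,\dots,U_\ell)$. For a vertex $v$, let $t^v$ be the product of the variables of the edges at $v$, and put $\omega=\sum_v t^v$.

\begin{defn}
Let $R$ be a quotient of $\F[t_p:p\in P]$ by a monomial ideal. A \emph{complex for $\Theta$ over $R$} is a direct sum, over finitely many $\s$, of free relatively $G(\Theta,\s)$--graded $R$--modules, together with an endomorphism $\partial$ of degree $(0,-1)$ such that $\partial^2=\omega\cdot\mathrm{id}$. We allow infinite rank, but the basis must occupy only finitely many degrees. The complex is \emph{minimal} if $\partial\equiv0 \pmod\n$. An \emph{equivalence} $\simeq$ is a homotopy equivalence which preserves $\s$ and is homogeneous on each summand.
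\end{defn}

If $C$ is a complex for $\Theta'\supset\Theta$, then setting $t_p=1$ for the edges not in $\Theta$ gives a complex $C|_\Theta$ for $\Theta$.

\section{The chain complex of a nice diagram}\label{sec:cpx}

\subsection{Polygons}

In this subsection $\DD$ is any $Z$--nice marked diagram. An \emph{empty polygon} from $\x$ to $\y$ is a domain which is an embedded bigon or rectangle with convex corners, and which contains no coordinates of $\x$ or $\y$ other than its corners.

A \emph{development} is an orientation preserving map from a rectangle of the square grid to $\Sigma$ with the following properties. It sends horizontal grid lines to $\als$ and vertical ones to $\bes$. It maps each cell either homeomorphically onto an unblocked rectangle, or as a branched double cover onto an unblocked bigon. If two developments agree at a lattice point, together with the directions there, then they agree on the intersection of their domains, by continuation from cell to cell.

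An immersed rectangle with convex corners which avoids $Z$ is a development. An immersed bigon with convex corners which avoids $Z$ contains exactly one bigon cell, by its Euler measure. Its double cover branched in that cell is a development $u\colon\Pi\to\Sigma$, where $\Pi$ is centered at $0$ and $u(-\zeta)=u(\zeta)$.

\begin{lem}\label{lem:embedded}
An immersed bigon with convex corners which avoids $Z$ is embedded. The same holds for an immersed rectangle, provided that the image of each corner has only one preimage.
\end{lem}

\begin{proof}
If a development $u\colon\Pi\to\Sigma$ identifies two points, then it identifies two lattice points. By continuation, $u\circ g=u$ on $\Pi\cap g^{-1}\Pi$, where $g$ is a translation or half-turn taking one of these points to the other. For a rectangle, this overlap contains a corner of $\Pi$, which is then identified with another point.

For a bigon, we may compose with $-1$ and assume that $g(\zeta)=c-\zeta$. We have $c\ne0$, since the two points are distinct in $\Pi/\pm1$. The overlap is symmetric about $c/2$ and contains this point, and $u$ is injective near $c/2$. So the overlap is the single point $c/2$, a contradiction.
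\end{proof}

The next lemma extends \cite[Theorem 3.3]{SW} and \cite[Propositions 6.9 and 6.10]{OSS} to diagrams with unblocked components.

\begin{lem}\label{lem:index}
Let $D\geq0$ be a 2--chain avoiding $Z$.
\begin{enumerate}
\item If $D$ covers a bank, then $D\ge A$ for some unblocked component $A$. Every unblocked component is an annulus made of rectangles, or a disk made of two bigons and some rectangles.
\item If $D$ is periodic, then it is a sum of unblocked components.
\item If $D\ne0$ is a domain from $\x$ to $\y$, then $\mu(D)\geq1$. Equality holds exactly when $D$ is an empty polygon.
\end{enumerate}
\end{lem}

\begin{proof}
An unblocked region has at most two $\beta$--segments. If the regions along a bank of an $\alpha$--curve are all unblocked, their union is therefore closed under crossing $\beta$--segments, and is a cycle or a chain of regions. This proves (1). A nonzero periodic $D$ covers a bank, so (2) follows by induction.

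For (3), note that $e$ and the point measures are nonnegative. Suppose that $\mu(D)\le1$. Then $D$ covers no bank, since otherwise $\mu(D)=\mu(D-A)+2\ge2$. The jump in multiplicity across a curve takes at most two, consecutive, values, so one of these is $0$. Hence $\partial D$ consists of one embedded arc on each curve on which $\x$ and $\y$ differ.

Let $n\geq1$ be the number of coordinates in which they differ. Each of the $2n$ corners contributes at least $\frac14$ to $\mu$, so $n\le2$. The multiplicities at a corner are $(1,0,0,0)$ or $(1,1,1,0)$, and the latter can occur only if $n=1$. Copies of the regions can now be glued to an immersed surface $S$ with these corners and with $e(S)=e(D)$; see \cite[Proposition 6.8]{OSS}. It has no closed components.

If $n=1$, then $\partial S$ is connected and $\chi(S)$ is odd. A reflex corner would give $e(S)=\chi(S)\geq1$, which is too large. So all corners are convex. Every component of $S$ has nonnegative Euler measure and is therefore a disk. Thus $S$ is one bigon or one rectangle, since two bigons would give $\mu\geq2$. Its Euler measure and corners already account for $\mu=1$. So $D$ contains no other coordinates, and it is embedded by Lemma~\ref{lem:embedded}. The converse is immediate.
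\end{proof}

Let $C(\DD,Z)$ be the free module on the generators over $\F[t_p]/(t_z:z\in Z)$, with
\[
\partial\x=\sum_{\y}\ \sum_{D}\ t^{n(D)}\,\y .
\]
Here $D$ runs over the empty polygons from $\x$ to $\y$ which avoid $Z$.

\begin{prop}
$\partial^2=\omega\cdot\mathrm{id}$.
\end{prop}

\begin{proof}
The argument is that of \cite[Theorem 6.11]{OSS}, with the unblocked components taken into account. Let $E\geq0$ be a domain of index two from $\x$ to $\z$ which avoids $Z$. A \emph{decomposition} is an expression $E=D_1+D_2$ by nonzero nonnegative domains $D_1\in\pi_2(\x,\y)$ and $D_2\in\pi_2(\y,\z)$. By additivity and Lemma~\ref{lem:index}, the $D_i$ are automatically empty polygons.

If $E$ is an unblocked component, then $\x$ has one coordinate on each of its boundary circles. The arcs across $E$ from these points cut it into two polygons, exactly one of which starts at $\x$. So there is exactly one decomposition, and these terms add up to $\omega\x$. For every other $E$ we construct a free involution on the decompositions.

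Call a terminal corner of $D_1$ \emph{shared} if it is an initial corner of $D_2$. If there is no shared corner, exchange the order of the two polygons.

At a shared corner the polygons occupy adjacent quadrants, so a side of each runs along the same ray. These two sides have different lengths. Indeed, if they had a common endpoint, the other two sides issuing from that point would run in opposite directions along one curve, each as far as the coordinate of $\y$ on it. Then $E$ would cover a bank, and would be a component.

At each shared corner, glue $D_1$ to $D_2$ along the shorter side, which we call a \emph{seam}. This gives an immersed surface $S$ with one reflex corner for each shared corner. At a reflex corner there are two \emph{cuts}, obtained by prolonging the $\alpha$--side or the $\beta$--side until it meets $\partial S$. The seam is one of them. Replace each seam by the other cut. We claim that this divides $S$ into two disks with convex corners, one of which has all its initial corners in $\x$ or all its terminal corners in $\z$.

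If there is one shared corner, then $S$ is a disk, and the piece which has the reflex point as a corner has the required property. If there are two, then both $D_i$ are rectangles and $S$ is an annulus. There are two cases.

\emph{Both seams lie on $\bes$} (or, symmetrically, on $\als$). Then the reflex points are two corners of the rectangle with the shorter $\beta$--sides, and $S$ develops to the strip between two periodic monotone staircases. The new cuts lie on different $\alpha$--curves and run from one staircase to the other. They divide $S$ into two rectangles, one of which has both reflex points as corners.

\emph{The seams are of different kinds.} The reflex points cannot both be corners of the same $D_i$. If they were, they would be a single point of $\Sigma$, interior to two sides of the other, embedded, rectangle. So one new cut crosses $D_1$ and the other crosses $D_2$. The four resulting pieces are joined along the seams into two rectangles, one of which has two coordinates of $\x$ as corners.

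This proves the claim. The distinguished piece is a domain starting at $\x$ or ending at $\z$, so we obtain a second decomposition. Its shared corners are the ends of the new cuts, and the same construction applied to it returns the first one.
\end{proof}

\subsection{Rigidity}

\begin{lem}\label{lem:model}
Suppose that only finitely many monomials of $R$ have any given degree. Then every complex $C$ over $R$ is equivalent to a minimal one, whose basis is a homogeneous basis of $H_*(C/\n)$. An equivalence between minimal complexes is an isomorphism.
\end{lem}

\begin{proof}
By hypothesis, a matrix of degree zero with entries in $\n$ is nilpotent. So a homogeneous map of free modules which is invertible modulo $\n$ is invertible. This gives the second statement.

For the first, choose a homogeneous basis $\{h_i\}\cup\{a_j\}\cup\{\partial a_j\}$ of $C/\n$ in which the $h_i$ represent a basis of the homology. Lift the $h_i$ and the $a_j$ to $C$. Together with the elements $\partial a_j$ they form a basis of $C$. The $a_j$ and $\partial a_j$ span a contractible subcomplex, and the quotient is minimal.
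\end{proof}

\begin{lem}\label{lem:rigid}
Let $\DD$ be a full $Z$--nice diagram for $\Theta$, and let $R=\F[t_p]/(t_z:z\in Z)$.
\begin{enumerate}
\item Lemma~\ref{lem:model} applies to $R$ and its monomial quotients. If $Z=\{w_m\}$, it also applies to $\F[t_p]/\m^N$ and its monomial quotients.
\item Let $M$ be the free module on the generators of $\DD$ over a monomial quotient of $R$. The only homogeneous automorphism of $M$ is the identity. Every endomorphism of degree $(0,-1)$ has the form $\x\mapsto\sum c(D)\,t^{n(D)}\y$, where $D$ runs over empty polygons avoiding $Z$ and $c(D)\in\F$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\DD$ is full, a 2--chain $D$ is determined by $n(D)$, and $D\ge0$ exactly when $n(D)\geq0$.

A monomial of $R$ of degree zero thus comes from a nonnegative periodic domain of index zero avoiding $Z$. By Lemma~\ref{lem:index}(2) the monomial is $1$. Any infinite set of monomials contains two, one of which divides the other, so each degree contains only finitely many. If $Z=\{w_m\}$, the same reasoning applies to the monomials involving no $U_i$. Modulo $\m^N$ there are only finitely many monomials in the $U_i$. This proves (1).

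If $n(D)$ is divisible by an integer, then so is $D$. Hence $G(\Theta,\s)$ is torsion free. A homogeneous automorphism permutes the finite set of degrees of the generators with structure $\s$, so its degree is torsion, and therefore zero. Now a term $t^a\y$ in the image of $\x$, under a map of degree $(0,-j)$, comes from a nonnegative domain from $\x$ to $\y$ of index $j$ avoiding $Z$. Lemma~\ref{lem:index}(3) finishes the proof.
\end{proof}

Let $\DD$ be full and $Z$--nice, and let $D$ be an empty polygon avoiding $Z$. Write $P_D$ for the set of marks outside $D$. At the coordinate of the initial generator on any given curve, one of the two adjacent segments of that curve has both neighboring regions outside $D$. In particular, $D$ contains no curve and no nonzero periodic domain, and $P_D$ is covering.

For a complex $C$ over $\F[t_p]/(t_z:z\in Z)$, let $C_D$ be obtained by setting $t_p=0$ for $p\in P_D$ and $t_p=1$ for the other marks. This is an ordinary chain complex, which we regard as ungraded. The next result reduces questions about $C$ to questions about such complexes.

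\begin{prop}\label{prop:recog}
Let $\DD$ be a full $Z$--nice diagram for $\Theta$, and let $C$ be a complex for $\Theta$ over $\F[t_p]/(t_z:z\in Z)$. Suppose that
\begin{enumerate}
\item $H_*(C/\n)\cong C(\DD,Z)/\n$, compatibly with $\SpinC$ structures and relative gradings, and
\item $\dim H_*(C_D)=\dim H_*(C(\DD,Z)_D)$ for every empty polygon $D$ avoiding $Z$.
\end{enumerate}
Then $C\simeq C(\DD,Z)$.
\end{prop}

\begin{proof}
By (1) and the last two lemmas, we may replace $C$ by a minimal complex on the generators of $\DD$, whose differential counts each empty polygon $D$ with some coefficient $c(D)$. We show that $c(D)=1$, by induction on the number of regions in $D$.

The differentials of $C_D$ and $C(\DD,Z)_D$ count only polygons contained in $D$. By induction they can differ only on polygons with the same support as $D$. Let such a polygon go from $\x$ to $\y$. The only coordinates of $\x$ and $\y$ in $D$ are its corners, so no other polygon contained in $D$ starts or ends at $\x$ or $\y$. Hence $\x$ and $\y$ span a direct summand of both complexes. Each such polygon with coefficient $0$ raises the dimension of the homology by two, so by (2) there are none.
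\end{proof}

In particular, the hypotheses hold if $C/(t_p:p\in Z')\simeq C(\DD,Z')$ for $Z'=P$ and for every $Z'=P_D$. All these sets $Z'$ are covering.

\section{Heegaard moves and chain complexes}\label{sec:moves}

The goal of this section is the following result.

\begin{thm}\label{thm:nice}
Let $Z$ be a nonempty set of edges of $\Theta$. Any two $Z$--nice diagrams for $\Theta$ have equivalent complexes $C(\DD,Z)$.
\end{thm}

We will use one remark repeatedly. Suppose that no nonzero periodic domain avoids $P$. Then a domain avoiding $P$ is determined by its endpoints. The total multiplicity on any set of regions therefore defines a filtration of $C(\DD,P)$, and the associated graded complex is obtained by blocking these regions. Thus, \emph{in proving acyclicity we are free to block further regions.}

\subsection{Removing a bigon}

In this subsection all marks are blocked. The marks need not include the $w_i$; if they do not, the gradings are to be ignored. A \emph{free bigon} is an immersed bigon with convex corners which contains no marks. It may consist of many regions. A corner of it is \emph{exposed} if the opposite quadrant belongs to a marked region.

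\begin{lem}\label{lem:block}
Let $\DD$ be $P$--nice, and suppose that no nonzero periodic domain avoids $P$. Let $B$ be a free bigon with an exposed corner. Then the isotopy which removes all crossings in $B$ gives a $P$--nice diagram $\DD_1$, and $C(\DD,P)$ and $C(\DD_1,P)$ have isomorphic graded homology.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:embedded}, $B$ is embedded. It consists of $i$ nested $\alpha$--arcs and $j$ nested $\beta$--arcs, including its sides, and each of the former meets each of the latter twice. Label its cells by pairs $(u,v)\sim(-u,-v)$ with $|u|<j$ and $|v|<i$. Extend the labels to the regions bordering $B$, which have $|u|=j$ or $|v|=i$. The regions opposite the two corners are $(j,i)$ and $(-j,i)$. By symmetry, suppose that the first is marked.

The isotopy pulls the two families of arcs apart. It merges $(j,i)$ with $(-j,i)$. It joins $(u,i)$ to $(-u,i)$ for $0<u<j$, and $(j,v)$ to $(j,-v)$ for $0<v<i$, by bands whose two edges belong to the same family. Finally, it removes two corners from each of $(0,i)$ and $(j,0)$. Only the first of these changes lowers the Euler measure, and it produces a marked region. So every unmarked region of $\DD_1$ has $e\geq0$. One without corners would be a disk or an annulus bounded by curves of one family, that is, an unmarked component. Hence $\DD_1$ is $P$--nice.

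Let $\nu(\x)$ be the number of coordinates of $\x$ in $B$. For $D\in\pi_2(\x,\y)$, write $n(u,v)$ for the multiplicities. Summing \eqref{eq:corner} over the crossings in $B$ gives
\[
n(-j,i)-n(j,i)=\pm\big(\nu(\x)-\nu(\y)\big),
\]
with a sign independent of $D$. Since $(j,i)$ is blocked, $\nu$ is monotone under the differential and defines a filtration.

The generators with $\nu=0$ are those of $\DD_1$. For a domain between two of them, \eqref{eq:corner} says that
\[
n(u,v)=n(u,i)+n(j,v)-n(j,i)
\]
in $B$. Forgetting these multiplicities is therefore a bijection onto the domains of $\DD_1$. It preserves $n(D)$ and the point measures. It changes the Euler measure by $\pm\frac12\big(n(0,0)-n(0,i)-n(j,0)+n(j,i)\big)=0$. When $n(j,i)=0$, it also preserves nonnegativity in both directions. By Lemma~\ref{lem:index}, the part with $\nu=0$ is $C(\DD_1,P)$.

It remains to show that the part with $\nu>0$ is acyclic. Block all regions outside $B$. The set of $\alpha$--arcs of $B$ which carry a coordinate is now preserved, so we may fix it. Let $a$ be the innermost of these arcs, and block also the regions outside the bigon that $a$ cuts from $B$. The only polygons left are the bigons between $a$ and the $\beta$--arcs of $B$, and all of these are empty. They pair each generator with the one obtained by moving its coordinate on $a$ to the other crossing with the same $\beta$--arc. So the complex is a sum of acyclic two-term complexes.
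\end{proof}

\begin{lem}\label{lem:exposed}
Let $\DD_0$ be either a full diagram, or the result of deleting from a full diagram the marks in an empty rectangle $D$ made of rectangular regions. Let $P$ be its set of marks. Then every $P$--nice diagram $\DD$ isotopic to $\DD_0$ can be reduced to $\DD_0$ by the moves of Lemma~\ref{lem:block}.
\end{lem}

\begin{proof}
No nonzero periodic domain avoids $P$. Moreover $\DD_0$ contains no unmarked bigon and no unmarked annulus between two curves, so Lemma~\ref{lem:minimal} applies. Thus $\DD$ is obtained from $\DD_0$ by elementary finger moves, through diagrams which need not be nice. By induction on the number of crossings, it suffices to find a free bigon with an exposed corner in $\DD$ whenever at least one move is made.

A finger move in a marked region creates such a bigon. Indeed, the quadrants opposite the corners of the new bigon lie in the pieces of that region, and one piece is marked.

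A finger move along an arc $\gamma$ in an unmarked region preserves the existence of such a bigon $B$. No marked region is cut, so the exposed corner stays exposed. The move deforms the $\alpha$--side of $B$ by thin fingers, which point either outward or inward along lifts of $\gamma$. If a lift runs from the $\alpha$--side to the $\beta$--side, the finger cuts $B$ in two. In all cases, the piece containing the exposed corner is again a free bigon.

This settles the full case. In the other case, suppose first that all the moves take place in the interior of $D$. Then the unmarked regions of $\DD$ have total Euler measure zero, and they include a bigon. This contradicts niceness. So consider the first move whose arc $\gamma$ is not in the interior of $D$. We may assume that it lies in an unmarked region. Then $\gamma\subset D$, and it has an end on a side of $D$, say on an $\alpha$--side. Its other end lies on a $\beta$--arc crossing $D$, possibly a side. Follow this arc to the given $\alpha$--side, which it meets in a point $q$. The arc, the side and $\gamma$ bound a triangle in $D$, and the move turns this triangle into a free bigon with a corner at $q$. The opposite quadrant is outside $D$, so this corner is exposed.
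\end{proof}

\subsection{Invariance under isotopies}

\begin{prop}\label{prop:iso}
If $Z$ is covering, and $\DD$ and $\DD'$ are isotopic $Z$--nice diagrams for $\Theta$, then $C(\DD,Z)\simeq C(\DD',Z)$.
\end{prop}

\begin{proof}
Suppose first that $\DD$ is full. We apply Proposition~\ref{prop:recog} to $C=C(\DD',Z)$. Condition (1) follows from Lemmas~\ref{lem:block} and~\ref{lem:exposed}. For (2), delete the marks in $D$ from both diagrams. They remain nice, and their complexes with all remaining marks blocked are $C(\DD,Z)_D$ and $C_D$. If $D$ is a rectangle, the same two lemmas apply directly. If $D$ is a bigon, it is now a free bigon with exposed corners. Removing it turns $\DD$ into a full diagram, to which $\DD'$ can also be reduced.

In general, make $\DD$ and $\DD'$ full by adding disjoint sets of marks $Q$ and $Q'$. Let $f_\tau$ be an isotopy of $\Sigma$, fixing $P$, which carries $\als$ to $\als'$. We may assume that the paths $f_\tau(Q)$ miss $Q'$. Choose an isotopy $h_\tau$ which fixes $P\cup Q'$ and agrees with $f_\tau$ on $Q$. Then
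\[
\als''=h_1^{-1}f_1(\als)=h_1^{-1}(\als')
\]
is isotopic to $\als$ relative to $P\cup Q$, and to $\als'$ relative to $P\cup Q'$. Construct $\bes''$ in the same way. By Lemma~\ref{lem:nicify}, make $(\als'',\bes'')$ into a $Z$--nice diagram $\DD''$ by an isotopy relative to $P\cup Q\cup Q'$.

By the first case, setting the variables of $Q'$ equal to $1$ in $C(\DD'',Z)$ gives the complex of $\DD$ with marks $P\cup Q$, up to equivalence. The same holds with the roles exchanged. Setting all the added variables equal to $1$ proves the proposition.
\end{proof}

For covering $Z$ we may now define $C(\DD,Z)$ for an arbitrary diagram $\DD$, up to equivalence, by using any isotopic $Z$--nice diagram. This is compatible with enlarging $Z$ and with deleting marks other than the $w_i$ and those of $Z$.

\subsection{Invariance under handle slides}

Let $\DD'$ be obtained from $\DD$ by sliding $\alpha_1$ over $\alpha_2$ along an arc $\delta$. Slides of $\beta$--curves are symmetric.

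\begin{lem}\label{lem:slide}
Suppose that $Z$ is covering, that $\DD$ is full and $Z$--nice, and that its regions are disks. Suppose that two points of $Z$ are joined by an arc $\lambda$ which misses $\bes$ and $\delta$, and which crosses $\als$ exactly once, on $\alpha_1$. Then $C(\DD,Z)\simeq C(\DD',Z)$.
\end{lem}

\begin{proof}
Move the initial point of $\delta$ along $\alpha_1$, without crossing $\lambda$, to the segment which $\lambda$ meets. Push the $\beta$--arcs which cross $\delta$ along $\delta$ and across $\alpha_2$. Now $\delta$ lies in a blocked region, and the region across $\alpha_1$ from its initial point is also blocked. Next take the end of this segment which is separated from $\lambda$ by $\delta$. Push a finger of the $\beta$--curve there along $\alpha_1$, then along $\delta$, and across $\alpha_2$. This produces a $\beta$--segment $b$ parallel to $\delta$.

By the second part of Lemma~\ref{lem:nicify} we obtain a $Z$--nice diagram $\DD^0$, isotopic to $\DD$, with the following properties. The arc $\delta$ runs next to $b$ in a blocked region $X_1$, and the region $X$ across $\alpha_1$ from its initial point is blocked.

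Let $\DD^1$ be the result of the slide in $\DD^0$. The new curve $\alpha_1'$ agrees with $\alpha_1$, except that it makes a detour along $\delta$ and around $\alpha_2$. The band along $\delta$ cuts a bigon $X_2$, adjacent to $b$, from $X_1$. The strip between $\alpha_1'$ and $\alpha_2$ consists of rectangles, apart from one cell which merges with $X$. So $\DD^1$ is $Z$--nice.

Each crossing $e_i$ on $\alpha_2$ has a neighbor $f_i$ on the detour. Put $\nu(\x)=1$ if $\x$ contains some $f_i$, and $\nu(\x)=0$ otherwise. Comparing the jumps in multiplicity across the two edges of the band gives
\[
n_{X_2}(D)-n_{X_1}(D)=\pm\big(\nu(\x)-\nu(\y)\big),
\]
with a fixed sign. So $\nu$ defines a two-step filtration of $C(\DD^1,Z)$.

The generators with $\nu=0$ are those of $\DD^0$. In a domain between two of them, the multiplicity of a cell of the strip exceeds that of its neighbor across $\alpha_1'$ by $c=n_X-n_{X_1}$. Forgetting the strip is thus a bijection onto the domains of $\DD^0$, and it preserves $n(D)$. In $\DD^1$ the total point measure is larger by $c$, because of the two coordinates on $\alpha_2$. The Euler measure is smaller by $c$, because $X$ has gained four corners and $e(X_1)+e(X_2)$ exceeds the old $e(X_1)$ by one. So the index is preserved. For domains avoiding $Z$ we have $c=0$, and nonnegativity is preserved as well. Hence the part with $\nu=0$ is $C(\DD^0,Z)$.

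Reduce the part with $\nu=1$ modulo $\n$, and block all regions other than the rectangles of the strip. What remains is, for each $i\ne j$, a single rectangle between generators containing $\{f_i,e_j\}$ and $\{f_j,e_i\}$. This complex is acyclic. By Lemmas~\ref{lem:model} and~\ref{lem:rigid}(1), the part with $\nu=1$ is contractible.
\end{proof}

\begin{prop}\label{prop:slide}
If $Z$ is covering, then $C(\DD,Z)\simeq C(\DD',Z)$ for every handle slide.
\end{prop}

\begin{proof}
We may assume that $\DD$ is $Z$--nice and that its regions are disks. Add marks off $\delta$ so that $\DD$ becomes full, and so that every segment of $\alpha_1$ is crossed by a short arc which joins two marks and misses $\delta$. Perform the slide avoiding all marks. It suffices to prove the statement with the new marks, since we can then set their variables equal to $1$.

Let $Z'$ be the set of all marks, or one of the sets $P_D$. Some segment of $\alpha_1$ has both neighboring regions outside $D$, so Lemma~\ref{lem:slide} applies to $Z'$. Thus $C(\DD',Z')\simeq C(\DD,Z')$, and Proposition~\ref{prop:recog} concludes the proof.
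\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nice}]
Suppose first that $Z$ is covering. By Propositions~\ref{prop:iso} and~\ref{prop:slide}, only stabilizations remain to be considered. A curve can be moved across the stabilizing torus by two handle slides. So we may assume that the diagram is $Z$--nice and is stabilized in a blocked region. The complex is then unchanged.

Now let $Z$ be arbitrary, and let $\DD$ and $\DD'$ be $Z$--nice. If $\DD$ is full, the theorem follows from Proposition~\ref{prop:recog} and the covering case. In general, make both diagrams full. This gives graphs $\Theta_1$ and $\Theta_2$ containing $\Theta$. By Corollary~\ref{cor:exists}, their union has a $Z$--nice diagram $\DD''$. By the full case, $C(\DD'',Z)$ restricts on $\Theta_1$ and $\Theta_2$ to the complexes of the two full diagrams, up to equivalence. Restricting further to $\Theta$ gives the result.
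\end{proof}

We write $C(\Theta,Z)$ for the resulting equivalence class. For $Z\subset Z'$, and for $\Theta\subset\Theta'$ with $Z$ in $\Theta$, the definition gives
\begin{equation}\label{eq:compat}
C(\Theta,Z)/(t_p:p\in Z')\simeq C(\Theta,Z'),\qquad C(\Theta',Z)|_\Theta\simeq C(\Theta,Z).
\end{equation}

\section{Gluing the complexes of nice diagrams}\label{sec:glue}

Fix an integer $N\geq1$; it serves only to make Lemma~\ref{lem:model} applicable. Put $u_m=U_mU_{m+1}\cdots U_\ell$, and
\[
R_m(\Theta)=\F[t_p]/(u_m,\m^N),\qquad C_i(\Theta)=C(\Theta,\{w_i\})/\m^N .
\]
For $m<\ell$, comparing bases of monomials shows that
\begin{equation}\label{eq:fiber}
R_m=R_m/(U_m)\ \times_{R_{m+1}/(U_m)}\ R_{m+1}.
\end{equation}
So a matrix over $R_m$ is the same thing as a pair of matrices, over $R_m/(U_m)$ and over $R_{m+1}$, which agree on the common quotient.

Call a complex $L$ for $\Theta$ over $R_m(\Theta)$ \emph{locally standard} if $L/U_i\simeq C_i(\Theta)$ for all $i\geq m$. By \eqref{eq:compat}, this property is preserved by restriction to subgraphs.

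\begin{lem}\label{lem:glueexist}
For every $\Theta$ and $m$ there is a locally standard complex over $R_m(\Theta)$.
\end{lem}

\begin{proof}
We use downward induction on $m$, for all graphs at once. For $m=\ell$ take $C_\ell(\Theta)$. Let $m<\ell$. We are free to enlarge $\Theta$, so we may assume that it has a full $\{w_m\}$--nice diagram $\DD$. Put $C=C(\DD,\{w_m\})/\m^N$.

Let $M$ be a minimal model of a locally standard complex over $R_{m+1}(\Theta)$. Since $M/\n\simeq C(\Theta,P)$, its graded basis can be identified with the generators of $\DD$. For $i>m$, both $M/(U_i,U_m)$ and $C/U_i$ are minimal complexes equivalent to $C(\Theta,\{w_i,w_m\})/\m^N$. They are therefore isomorphic. By Lemma~\ref{lem:rigid}(2) the isomorphism is the identity, so their differentials are \emph{equal}.

Every nonzero monomial of $R_{m+1}/(U_m)$ is prime to some $U_i$ with $i>m$. Hence the differentials of $M$ and $C$ agree over $R_{m+1}/(U_m)$. By \eqref{eq:fiber} they define a matrix over $R_m$. It has the correct degree, and its square is $\omega$, since this holds in both factors. The resulting complex is locally standard.
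\end{proof}

A \emph{tower} over $\Theta$ is a sequence $\Theta\subset\Theta_1\subset\dots\subset\Theta_\ell$ in which each $\Theta_m$ has a full $\{w_m\}$--nice diagram $\DD_m$. Towers exist: apply Corollary~\ref{cor:exists} to the previous graph, and add marks.

\begin{lem}\label{lem:glueunique}
Fix a tower over $\Theta$. Let $L$ and $L'$ be complexes for $\Theta_\ell$ over $R_1(\Theta_\ell)$ such that, for every $m$,
\begin{equation}\label{eq:tower}
L|_{\Theta_m}/U_m\simeq C_m(\Theta_m),
\end{equation}
and similarly for $L'$. Then $L|_\Theta\simeq L'|_\Theta$.
\end{lem}

\begin{proof}
We show by downward induction that $L|_{\Theta_m}/u_m\simeq L'|_{\Theta_m}/u_m$. For $m=\ell$ this is \eqref{eq:tower}.

For $m<\ell$, let $M$ and $M'$ be minimal models of these two complexes. By \eqref{eq:tower} and Lemma~\ref{lem:rigid}(2), their bases can be identified with the generators of $\DD_m$, and then their differentials are equal modulo $U_m$. Restricting the inductive hypothesis to $\Theta_m$ gives an isomorphism $\phi\colon M/u_{m+1}\to M'/u_{m+1}$. By Lemma~\ref{lem:rigid}(2), $\phi$ is the identity modulo $U_m$. By \eqref{eq:fiber}, $\phi$ and the identity map $M/U_m\to M'/U_m$ combine to an isomorphism $M\to M'$.
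\end{proof}

\begin{defn}
Choose a tower over $\Theta$, and a locally standard complex $L$ over $R_1(\Theta_\ell)$. Put $K(\Theta)=L|_\Theta$.
\end{defn}

\begin{thm}\label{thm:K}
The equivalence class of $K(\Theta)$ is independent of the choices. It is locally standard, and $K(\Theta')|_\Theta\simeq K(\Theta)$ whenever $\Theta\subset\Theta'$. Any complex $L$ satisfying \eqref{eq:tower} for some tower has $L|_\Theta\simeq K(\Theta)$.
\end{thm}

\begin{proof}
Given two towers, put their top graphs in general position, and choose a locally standard complex $L''$ for the union. Its restriction to either top graph satisfies \eqref{eq:tower}. By Lemma~\ref{lem:glueunique}, both choices give $L''|_\Theta$, up to equivalence. The same lemma gives the last statement. Finally, a tower over $\Theta'$ is also a tower over $\Theta$.
\end{proof}

The theorem also shows that $K(\Theta)$ is compatible with lowering $N$. Note that the proof of Lemma~\ref{lem:glueexist} constructs $K(\Theta)$ explicitly from the polygon counts in $\DD_\ell,\dots,\DD_1$, by Gaussian elimination.

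\section{Heegaard Floer homologies}\label{sec:hom}

\subsection{Adding a basepoint}

Let $\Theta^+$ be obtained from $\Theta$ by adding a new source and a new sink, the edge $w_{\ell+1}$ between them, and an edge $e$ from the $\ell$th source $v$ to the new sink. The added part is a path attached at one end, so $\Theta^+$ is well defined up to isotopy. The grading groups do not change. The variable $t_e$ has degree zero, and $U_{\ell+1}$ has the same degree as $t^v$, where $t^v$ is formed in $\Theta$. We have
\[
\omega(\Theta^+)=\omega(\Theta)+(1+t_e)(U_{\ell+1}+t^v).
\]
For a complex $L$ for $\Theta^+$, let $L^\flat$ be the result of substituting $U_{\ell+1}=t^v$. We regard it as a complex for $\Theta$ of infinite rank, by forgetting the action of $t_e$. This operation commutes with restriction to subgraphs of $\Theta$.

\begin{prop}\label{prop:stab}
$\big(K(\Theta^+)/(U_1\cdots U_\ell)\big)^\flat\simeq K(\Theta)$.
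\end{prop}

\begin{proof}
Choose a tower over $\Theta$, and apply the last statement of Theorem~\ref{thm:K} to $\big(K(\Theta_\ell^+)/(U_1\cdots U_\ell)\big)^\flat$. It suffices to show that
\[
C(\Theta_m^+,\{w_m\})^\flat\simeq C(\DD_m,\{w_m\})\qquad\text{for } 1\le m\le\ell .
\]
By Proposition~\ref{prop:recog}, it is enough to check this after blocking an arbitrary covering set $Z'\ni w_m$ of edges of $\Theta_m$. Then $t^v=0$, so the left side becomes $C(\Theta_m^+,Z'\cup\{w_{\ell+1}\})$, with the action of $t_e$ forgotten.

By Theorem~\ref{thm:nice}, we may compute this in any nice diagram. Choose a region of $\DD_m$ which contains a point of $Z'$ and lies in the $\alpha$--component of $v$. Inside it draw two small circles $\alpha'$ and $\beta'$ which meet in two points. Put $w_{\ell+1}$ inside both circles, and put $e$ inside $\beta'$ only. This is a nice diagram for $\Theta_m^+$. The only new polygons are two bigons, which go in the same direction and have weights $1$ and $t_e$. Its complex is therefore
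\[
C(\DD_m,Z')\otimes\Big(\F[t_e]\xrightarrow{\ 1+t_e\ }\F[t_e]\Big).
\]
Once the action of $t_e$ is forgotten, this is equivalent to $C(\DD_m,Z')$.
\end{proof}

\subsection{The invariant}

Let $\Gamma_1$ consist of the single edge $w_1$, and let $\Gamma_{\ell+1}=\Gamma_\ell^+$. So $\Gamma_\ell$ is a path, with edges $w_1,\dots,w_\ell$ and further edges from the $j$th source to the $(j+1)$st sink. Write $t_1,\dots,t_{\ell-1}$ for the variables of the latter. The embedding of $\Gamma_\ell$ in $Y$ is unique up to isotopy. Its grading group is $\Z/\delta(\s)\Z$, with $t_j$ in degree $0$ and $U_i$ in degree $-2$, and
\begin{equation}\label{eq:path}
\omega(\Gamma_\ell)=\sum_{j<\ell}(1+t_j)(U_j+U_{j+1}).
\end{equation}

\begin{defn}
Take $N\geq\ell$, and set $U_1=\dots=U_\ell=U$ in $K(\Gamma_\ell)$. By \eqref{eq:path} the result is a chain complex. Let $T_\ell$ denote this complex, regarded as a free complex over $\F[U]/U^\ell$. Let $M_\ell(Y,\s)$ be the minimal model of its summand for $\s$.
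\end{defn}

The minimal model exists by the proof of Lemma~\ref{lem:model}, since $U$ is nilpotent. The variables $t_j$ play the role of the twisted coefficients of \cite[Section 9]{OSS}: they cancel the tensor factors that the extra basepoints would otherwise contribute.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:K}, and the uniqueness of $\Gamma_\ell$, the homotopy type of $T_\ell$ depends only on $Y$. An orientation preserving diffeomorphism carries graphs and diagrams to graphs and diagrams. So the isomorphism type of $M_\ell$ is an invariant of $(Y,\s)$.

In $\Gamma_\ell$ the only edge at the $\ell$th source is $w_\ell$, so $t^v=U_\ell$. Take $N\geq\ell+1$ in Proposition~\ref{prop:stab}, and set all the $U_i$ equal. This gives $T_{\ell+1}/U^\ell\simeq T_\ell$, and hence $M_{\ell+1}/U^\ell\cong M_\ell$. In particular every $M_\ell$ has the same rank as $M_1$. This rank is finite, because $T_1$ is the polygon complex of a once-pointed nice diagram.

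Homogeneous changes of basis lift from $\F[U]/U^\ell$ to $\F[U]/U^{\ell+1}$. We can therefore choose bases in which the differential of $M_{\ell+1}$ reduces to that of $M_\ell$. The limit is a minimal complex $\CFc(Y,\s)$ over $\F[[U]]$.

Suppose that another minimal complex has the same reductions, up to isomorphism. The homogeneous isomorphisms between the reductions form an inverse system of nonempty finite sets. Its limit is nonempty, so the two complexes are isomorphic.
\end{proof}

The combinatorial minus, infinity, plus and hat groups are now defined as the homologies of the tensor products of $\CFc(Y,\s)$ with
\[
\F[[U]],\qquad \F((U)),\qquad \F((U))/U\F[[U]],\qquad \F,
\]
respectively. By Theorem~\ref{thm:main}, they are invariants of $(Y,\s)$.

\begin{rem}
If $c_1(\s)$ is torsion, one can say in advance which $M_\ell$ suffices. Suppose that the degrees of $M_1$ lie in an interval of length $d$. A term $U^a$ in the differential of $\CFc$ then satisfies $2a-1\le d$. So $M_\ell$ determines $\CFc$ as soon as $2\ell>d+1$.
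\end{rem}

\section{Appendix: The relation between $\CFc$ and $\CFm$}

We use the following results of the holomorphic theory.
\begin{enumerate}
\item[(a)] Only nonnegative domains have holomorphic representatives, and an empty polygon has an odd number of them up to translation \cite[Theorem 3.4]{SW}. By Lemma~\ref{lem:index}, in a $Z$--nice diagram the count of disks avoiding $Z$ is thus the count of polygons.
\item[(b)] For $\ell>1$, the broken disks in a domain of index two cancel in pairs, except that each $\alpha$-- or $\beta$--component contributes one boundary degeneration modulo $2$ \cite[Lemma 4.3 and Theorem 5.5]{OSlinks}.
\item[(c)] The Floer homology of an admissible balanced sutured diagram depends only on the sutured manifold \cite{Juh}.
\item[(d)] The completed complex of a weakly admissible diagram with $\ell$ basepoints, regarded as a complex over $\F[[U_1]]$, is quasi-isomorphic to $\CFm(Y,\s)$. See \cite[Theorem 4.4]{OSlinks}, \cite{Zem} for general $Y$, and \cite[Section 2]{MO} for completions.
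\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:ident}]
Fix $\ell>1$, and a tower over $\Gamma_\ell$ with diagrams $\DD_m$ and sets of marks $P_m$. By Lemma~\ref{lem:index}(2), every nonzero nonnegative periodic domain of $\DD_\ell$ covers some $w_i$. So $\DD_\ell$ is weakly admissible. Counting holomorphic disks in $\DD_\ell$ with weights $t^{n(D)}$ therefore defines a free module $L$ with an endomorphism $\partial$, whose entries are power series in the $U_i$ with coefficients polynomial in the other variables. By (b), $\partial^2=\omega$.

\emph{Step 1: $L$ recovers $K(\Gamma_\ell)$.} Put $C=L|_{\Theta_m}/U_m$. Its differential is homogeneous, so it is polynomial by Lemma~\ref{lem:rigid}(1). We check the hypotheses of Proposition~\ref{prop:recog} for $C$ and $\DD_m$.

Since $w_\ell\in P_m$, (a) shows that $C/\n$ is the polygon complex of $\DD_\ell$ with the marks $P_m$ blocked and the others deleted. Theorem~\ref{thm:nice} gives condition (1).

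For condition (2), consider the exterior of the graph formed by the edges of $\Theta_m$ outside $D$. The complex $C_D$ is its sutured Floer complex computed from $\DD_\ell$. By (a), $C(\DD_m,\{w_m\})_D$ is its sutured Floer complex computed from $\DD_m$. This manifold has $H_2=0$, since no periodic domain is supported in $D$, so both diagrams are admissible. Thus (2) follows from (c).

Hence $L/(u_1,\m^N)$ satisfies \eqref{eq:tower}, and by Theorem~\ref{thm:K} it restricts to $K(\Gamma_\ell)$. Put $X=L|_{\Gamma_\ell}$, $s_j=1+t_j$ and $V_j=U_j+U_{j+1}$. We have shown that
\[
T_\ell\simeq X/(V_1,\dots,V_{\ell-1},U_1^\ell).
\]

\emph{Step 2: removing the twisting.} By \eqref{eq:path}, $\partial^2=\sum s_jV_j$ on $X$. The quotient $X/(s_1,\dots,s_{\ell-1})$ is the ordinary completed complex with $\ell$ basepoints. We compare it with $X/(V_1,\dots,V_{\ell-1})$ by an elementary form of Kn\"orrer periodicity \cite{Kn}. (When $c_1(\s)$ is torsion, all differentials are polynomial, and the argument can be run in the $\Z$--graded polynomial rings.)

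Let $X'$ be a module on which $s$ and $V$ act injectively, with an endomorphism satisfying $\partial^2=sV$. Give $X'\oplus X'$ the differential
\[
d(a,b)=(\partial a+sb,\ Va+\partial b).
\]
The map $(a,b)\mapsto b$ is a surjective chain map onto $X'/V$. Its kernel is contracted by $(a,Vb)\mapsto(b,0)$. In the same way, $(a,b)\mapsto a$ is a quasi-isomorphism onto $X'/s$.

Apply this for $j=1,\dots,\ell-1$ to
\[
X'=X/(V_1,\dots,V_{j-1},s_{j+1},\dots,s_{\ell-1}),
\]
with $s=s_j$ and $V=V_j$. Together with (d), this connects the summand of $X/(V_1,\dots,V_{\ell-1})$ for $\s$ to $\CFm(Y,\s)$ by homogeneous quasi-isomorphisms of torsion free $\F[[U_1]]$--complexes.

These maps remain quasi-isomorphisms modulo $U_1$. So modulo $U_1^\ell$ they induce isomorphisms of minimal models. Thus $M_\ell(Y,\s)$ is the reduction modulo $U^\ell$ of the minimal model of $\CFm(Y,\s)$. This holds for all $\ell>1$, and the uniqueness statement of Theorem~\ref{thm:main} completes the proof.
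\end{proof}

\begin{thebibliography}{99}

\bibitem{AE} A. Alishahi and E. Eftekhary, \emph{A refinement of sutured Floer homology}, J. Symplectic Geom. 13 (2015).

\bibitem{Bao} Y. Bao, \emph{Heegaard Floer homology for embedded bipartite graphs}, RIMS K\^oky\^uroku, no. 2004.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{Juh} A. Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. 6 (2006), 1429--1457.

\bibitem{JTZ} A. Juh\'asz, D. Thurston and I. Zemke, \emph{Naturality and mapping class groups in Heegaard Floer homology}, arXiv:1210.4996.

\bibitem{Kn} H. Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).

\bibitem{Lip} R. Lipshitz, \emph{A cylindrical reformulation of Heegaard Floer homology}, Geom. Topol. 10 (2006).

\bibitem{MO} C. Manolescu and P. Ozsv\'ath, \emph{Heegaard Floer homology and integer surgeries on links}, arXiv:1011.1317.

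\bibitem{MOS} C. Manolescu, P. Ozsv\'ath and S. Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. 169 (2009).

\bibitem{MOST} C. Manolescu, P. Ozsv\'ath, Z. Szab\'o and D. Thurston, \emph{On combinatorial link Floer homology}, Geom. Topol. 11 (2007).

\bibitem{MOT} C. Manolescu, P. Ozsv\'ath and D. Thurston, \emph{Grid diagrams and Heegaard Floer invariants}, arXiv:0910.0078.

\bibitem{OSSU2} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{A combinatorial description of the $U^2=0$ version of Heegaard Floer homology}, arXiv:0811.3395.

\bibitem{OSS} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{Combinatorial Heegaard Floer homology and nice Heegaard diagrams}, arXiv:0912.0830.

\bibitem{OSSsigns} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{Combinatorial Heegaard Floer homology and sign assignments}, arXiv:1301.0480.

\bibitem{OS1} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and topological invariants for closed three-manifolds}, Ann. of Math. 159 (2004).

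\bibitem{OS2} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).

\bibitem{OSlinks} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. 8 (2008).

\bibitem{Pla} O. Plamenevskaya, \emph{A combinatorial description of the Heegaard Floer contact invariant}, Algebr. Geom. Topol. 7 (2007).

\bibitem{Sar} S. Sarkar, \emph{Maslov index formulae for Whitney $n$-gons}, J. Symplectic Geom. 9 (2011).

\bibitem{SW} S. Sarkar and J. Wang, \emph{An algorithm for computing some Heegaard Floer homologies}, Ann. of Math. 171 (2010); arXiv:math/0607777.

\bibitem{Zem} I. Zemke, \emph{Graph cobordisms and Heegaard Floer homology}, arXiv:1512.01184.

\bibitem{Zhan} B. Zhan, \emph{Combinatorial proofs in bordered Heegaard Floer homology}, arXiv:1405.3004.

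\end{thebibliography}

\end{document}
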